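\documentclass[11pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.3in, right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
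\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ara}{\operatorname{ara}}

\begin{document}

\title[Cohomological dimension, defining equations, and curves]{Cohomological dimension, defining equations, and curves in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an $n$-dimensional complete regular local ring of positive residue characteristic, possibly ramified.
We prove that every ideal of $S$ that is not primary to the maximal ideal is generated, up to radical, by $n-1$ elements.
Over these rings, the Hartshorne--Lichtenbaum vanishing theorem is therefore explained by equations.
We also prove the Cowsik--Nori theorem in mixed characteristic: every curve in an excellent regular local ring of mixed characteristic is a set-theoretic complete intersection, as is every curve in affine space over the integers.
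\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of equations needed to define a closed subset of the spectrum of a regular ring.
Local cohomology bounds this number from below, and we show that at the top of its range, the bound is exact.
Our main interest is in rings of mixed characteristic, with no restriction on ramification.

\subsection{History and motivation}
Let $I$ be an ideal of an $n$-dimensional regular local ring $S$.
The \emph{arithmetic rank} $\ara(I)$ is the least number of elements generating an ideal with the same radical as $I$.
The \emph{cohomological dimension} $\cd(I,S)$ is the largest $i$ with $H^i_I(S)\neq 0$.
The \v{C}ech complex gives the inequality
\[
\cd(I,S)\leq \ara(I).
\]

The two largest values of the left side are understood.
The Hartshorne--Lichtenbaum vanishing theorem (HLVT) says that $\cd(I,S)\leq n-1$ exactly when $\dim(S/I)\geq 1$ \cite{Har68}.
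For $S$ complete with separably closed residue field, the second vanishing theorem (SVT) says that $\cd(I,S)\leq n-2$ exactly when $\dim(S/I)\geq 2$ and $S/I$ has connected punctured spectrum.
The SVT is classical for rings containing a field \cite{Ogu73,PS73,HL90}.
Hern\'andez, N\'u\~nez-Betancourt, P\'erez, and Witt proved it in unramified mixed characteristic when the components of $\V(I)$ have dimension at least three \cite{HNBPW16}.
Zhang completed the unramified case \cite{Zha21}, and Scheffelin the ramified one \cite{Sch26}.
Further vanishing theorems in unramified mixed characteristic are due to Batavia \cite{Bat26} and Ma \cite{Ma26}.

These theorems remove obstructions to defining $\V(I)$ by few equations, but they produce no equations.
To ask whether the HLVT holds with $\ara(I)$ in place of $\cd(I,S)$ is already to ask, when $\dim(S/I)=1$, the old question of whether every curve is a set-theoretic complete intersection.
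This question also motivated Cowsik's study of symbolic Rees algebras \cite{Cow84}.

Cowsik and Nori answered it for affine and algebroid curves in characteristic $p$, under mild hypotheses on the ground field \cite{CN78}.
Lyubeznik later showed that in characteristic $p$, a closed subset of affine $n$-space with no isolated points is defined by $n-1$ equations \cite{Lyu92}.
Over any field, local complete intersection curves in affine space are set-theoretic complete intersections, by work of Ferrand, Szpiro, and Mohan Kumar \cite{Fer75,Szp79,MK78}.
Special classes of singular curves in characteristic zero are treated in \cite{Bre79,Moh82,GS18}.

\subsection{A first vanishing theorem for arithmetic rank}
Our first result, proved in Section \ref{FVT: S}, upgrades the HLVT to a statement about equations whenever the residue characteristic is positive.

\begin{theoremx}[cf.\ Theorem \ref{main: T}]\label{A}
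Let $S$ be an $n$-dimensional complete regular local ring whose residue field has positive characteristic.
For a proper ideal $I$ of $S$, the following are equivalent:
\begin{enumerate}
\item $\dim(S/I)\geq 1$;
\item $H^n_I(S)=0$;
\item $I$ is generated up to radical by $n-1$ elements.
\end{enumerate}
\end{theoremx}

\noindent The residue field may be finite or imperfect, and $S/I$ need not be equidimensional.
It follows that $\ara(I)=\cd(I,S)$ whenever $H^{n-1}_I(S)\neq 0$, and for every $I$ if $n\leq 3$ (Corollary \ref{equal: C}).

\subsection{Curves in mixed characteristic}
For curves, we remove the completeness hypothesis and obtain global statements in Section \ref{global: S}.

\begin{theoremx}[cf.\ Theorem \ref{curves: T}]\label{B}
\leavevmode
\begin{enumerate}
\item Every one-dimensional ideal of an excellent regular local ring of positive residue characteristic is a set-theoretic complete intersection.
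\item Let $D$ be an excellent Dedekind domain whose residue fields at maximal ideals have positive characteristic, and let $m\geq 2$.
Every ideal of pure height $m$ in $D[X_1,\ldots,X_m]$ is generated up to radical by $m$ elements.
\end{enumerate}
\end{theoremx}

\noindent For instance, $D$ can be a ring of algebraic integers in a number field, or any discrete valuation ring of mixed characteristic.
To our knowledge, both theorems are new in mixed characteristic.
The closest earlier results are those of \cite{CN78} and \cite{Lyu92}.

Our plan for curves descends from that of Cowsik and Nori, who project the curve to a plane and then apply Frobenius.
A ramified ring offers neither tool.
In place of the cylinder over a projection, we construct a hypersurface through the curve that has regular normalization, and is singular only along a regular subscheme of codimension two in $\Spec(S)$ (Proposition \ref{pages: P}).
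In place of Frobenius, we correct the powers of a whole system of equations at once, using terms of higher order in those same equations (Lemma \ref{freeze: L}).
Ideals of higher dimension are handled by an induction through a class of singular rings.

We do not prove the analogous strengthening of the SVT, which would assert that connectedness forces $\ara(I)\leq n-2$.
Our method also gives nothing in residue characteristic zero; see Remark \ref{char0: R}.

\section{Background}

All rings are Noetherian, and $\ell$ denotes length.
A \emph{curve} in the spectrum of a local ring is a closed subset of dimension one, with its reduced structure.
We often abbreviate a list $f_1,\ldots,f_m$ to $f$.

\subsection{Equations in general position}
The following observation goes back to Kronecker.

\begin{lemma}\label{kronecker: L}
Let $I$ be an ideal of a local ring $A$ of dimension $m+2$, where $m\geq 0$.
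There exist $f_1,\ldots,f_m\in I$ and a closed set $Z$ such that $\V(f)=\V(I)\cup Z$ and $\dim(Z\cap \V(I))\leq 1$.
\end{lemma}

\begin{proof}
Choose $f_{i+1}\in I$ outside every minimal prime of $(f_1,\ldots,f_i)$ that does not contain $I$.
By induction, the components of $\V(f_1,\ldots,f_i)$ not contained in $\V(I)$ have dimension at most $m+2-i$.
Let $Z$ be the union of these components for $i=m$.
\end{proof}

\subsection{Perturbations and lengths}
Adding terms of higher order to the powers of a system of equations does not change its zero set.

\begin{lemma}\label{perturb: L}
Let $\g=(g_1,\ldots,g_s)$ be a proper ideal of a local ring $B$.
Fix $q\geq 1$ and elements $h_i\in g_i^q+\g^{q+1}$.
Then
\[
\g^{s(q-1)+1}\subseteq (h_1,\ldots,h_s)\subseteq \g.
\]
If $B$ is regular with regular system of parameters $g_1,\ldots,g_s$, then $\ell(B/(h))=q^s$.
\end{lemma}

\begin{proof}
We may assume that $s\geq 1$.
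Set $M=s(q-1)+1$.
Every monomial of degree $M$ in the $g_i$ is divisible by some $g_i^q$, so $\g^M\subseteq (h)+\g^{M+1}$.
Nakayama's lemma gives $\g^M\subseteq (h)$.
In the regular case, the initial forms of the $h_i$ are the $q$-th powers of the variables in the associated graded ring.
They form a regular sequence, so they generate the initial ideal of $(h)$.
\end{proof}

If $B$ is a one-dimensional local ring and $t$ is a nonzerodivisor in its maximal ideal, the associativity formula for multiplicities \cite[Theorem 14.7]{Mat86} reads
\begin{equation}\label{assoc: e}
\ell(B/tB)=\sum_{\p\ \text{minimal}} \ell(B_\p)\,\ell\big(B/(\p+tB)\big).
\end{equation}

\subsection{Local complete intersection curves}
The next theorem is needed only for Theorem \ref{B}(2).
It extends the results of \cite{Fer75,Szp79,MK78} to an arbitrary coefficient ring.

\begin{theorem}[Mandal--Roy \cite{MR87}]\label{MR: T}
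Let $J$ be an ideal of a polynomial ring $A[X]$ that is locally generated by a regular sequence of length $m\geq 2$.
If $J$ contains a monic polynomial and $\dim(A[X]/J)\leq 1$, then $J$ is generated up to radical by $m$ elements.
\end{theorem}

\noindent By Suslin's monic polynomial theorem \cite[Chapter III]{Lam06}, an ideal of $D[X_1,\ldots,X_m]$ of height greater than $\dim(D)$ contains a polynomial monic in $X_m$, after a change of variables.

\section{Curves in complete regular local rings}\label{curves: S}

In this section we find equations for a curve in a complete regular local ring.
We also control their restriction to a given regular hypersurface, which is essential in Section \ref{FVT: S}.

\subsection{A substitute for Frobenius}
In characteristic $p$, a congruence $g\equiv w \bmod \tau$ implies that $g^q\equiv w^q \bmod \tau^q$ for each power $q$ of $p$.
In mixed characteristic, there are error terms divisible by a high power of $p$.
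This familiar estimate underlies, for example, Witaszek's extension of Keel's theorem \cite{Wit22}.
Here we absorb the error terms into the ideal of the equations.

\begin{lemma}\label{freeze: L}
Let $(B,\n)$ be a local ring of residue characteristic $p>0$.
Suppose that $\tau,g_1,\ldots,g_s$ generate an $\n$-primary ideal, set $\g=(g_1,\ldots,g_s)$, and fix $w_i\in g_i+\tau B$.
Given $c\geq 1$, there exists $q_0\geq 1$ such that for every positive multiple $q$ of $q_0$, there are elements
\[
h_i\in g_i^q+\g^{q+1} \quad\text{with}\quad h_i\equiv w_i^q \bmod \tau^c \qquad (1\leq i\leq s).
\]
Moreover, $\V(h)=\V(g)$.
\end{lemma}

\begin{proof}
The ideal $\tau^cB+\g^c$ is $\n$-primary, so it contains some $p^N$.
Set $q_0=c!\,p^N$.
If $q_0$ divides $q$, then $p^N$ divides $\binom{q}{j}=\frac{q}{j}\binom{q-1}{j-1}$ for $0<j<c$.
Writing $w_i=g_i+\tau b_i$, we have
\[
w_i^q\equiv g_i^q+\sum_{0<j<c}\binom{q}{j}g_i^{q-j}\tau^jb_i^j \mod \tau^c.
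\]
Each term of the sum lies in $p^N\g^{q-c+1}\subseteq \tau^cB+\g^{q+1}$, which yields $h_i$.
The last assertion follows from Lemma \ref{perturb: L}.
\end{proof}

\begin{remark}\label{char0: R}
Lemma \ref{freeze: L} is our only use of the residue characteristic, and it fails in $\mathbb{Q}[[\tau,w]]$ for $g=w-\tau$ and $c=2$.
Indeed, $(w-\tau)^q\equiv w^q-q\tau w^{q-1}$ is not a unit multiple of $w^q$ modulo $\tau^2$.
\end{remark}

\subsection{A substitute for projection}
The next construction imitates the resolution of a plane curve by quadratic transformations, or equivalently its Hamburger--Noether expansion.
We blow up two parameters at a time and carry the others along.
It works in every characteristic.

\begin{proposition}\label{pages: P}
Let $(S,\n)$ be a complete regular local ring with regular system of parameters $t,y,z_1,\ldots,z_s$, where $s\geq 0$.
Let $C$ be a curve in $\Spec(S)$ with no component in $\V(t)$.
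Then there exist $x\in S$ vanishing on $C$, and a finite injective map $S/xS\to B=B_1\times\cdots\times B_k$, such that:
\begin{enumerate}
\item $x\equiv y^e \bmod t$ for some $e\geq 1$.
\item $(S/xS)_t=B_t$.
\item Each $B_j$ is a regular local ring with a regular system of parameters $\tau_j,z_1,\ldots,z_s$, where $\tau_jB_j=\sqrt{tB_j}$.
\item For each $j$, the preimage of $C$ in $\Spec(B_j)$ is $\V(g_1,\ldots,g_s)$ for some elements $g_i\in z_i+\tau_jB_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $y$ by $y+t^N$ for suitable $N\geq 1$, we may assume that $C$ has no component in $\V(ty)$.
Under this assumption, we prove the proposition with (1) replaced by
\begin{equation}\label{sym: e}
\V(x,t)=\V(x,y)=\V(t,y).
\end{equation}
Since $S/tS$ is factorial, \eqref{sym: e} implies (1) after multiplying $x$ by a unit.

Let $\cO_C$ be the coordinate ring of $C$.
Its normalization $\overline{\cO}_C$ is a finite module because $\cO_C$ is complete and reduced.
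We induct on the lexicographically ordered triple
\[
\iota=\Big(\ell(\overline{\cO}_C/\cO_C),\ \ell(\cO_C/(t,y)),\ \ell(\cO_C/(ty))\Big).
\]

Let $\pi\colon Y\to\Spec(S)$ be the blow-up of $(t,y)$.
It is regular, and its closed fiber is a projective line.
The strict transform of $C$ is the blow-up of $(t,y)\cO_C$, and is finite and birational over $C$.
Hence it is a disjoint union of complete local curves $C_Q$, indexed by finitely many closed points $Q$ of $Y$.
We regard $C_Q$ as a curve in the spectrum of $S_Q=\widehat{\cO}_{Y,Q}$.

\smallskip
\emph{Step 1: Parameters at $Q$.}
We choose a regular system of parameters $t',y',z_1,\ldots,z_s$ of $S_Q$, according to three cases.
\begin{enumerate}
\item[(a)] If $y/t$ vanishes at $Q$, take $(t',y')=(t,y/t)$.
If $t/y$ vanishes at $Q$, take $(t',y')=(t/y,y)$.
\end{enumerate}
Otherwise, $y/t$ is a unit at $Q$.
Take $t'=t$, and let $y'$ lift a uniformizer of the discrete valuation ring $S_Q/(t,z)$.
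We are free to change $y'$ by an element of $(t,z)$.
\begin{enumerate}
\item[(b)] Suppose that $t$ does not generate the maximal ideal of $\cO_{C_Q}$.
Then one of $y',z_1,\ldots,z_s$ lies outside $t\cO_{C_Q}$.
Adding some $z_i$ to $y'$ if necessary, we arrange that $y'\notin t\cO_{C_Q}$.
Adding a power of $t$, we also arrange that $C_Q$ has no component in $\V(y')$.
\item[(c)] Suppose that $t$ generates the maximal ideal of $\cO_{C_Q}$.
Subtracting a multiple of $t$, we arrange that $y'$ vanishes on $C_Q$.
\end{enumerate}

\smallskip
\emph{Step 2: A hypersurface at $Q$.}
In case (c), put $x_Q=y'$ and $B_Q=S_Q/y'S_Q$, and choose $g_i\in z_i+tS_Q$ vanishing on $C_Q$.
The regular curve $\V(y',g)$ contains $C_Q$, so equals it.
Thus (2)--(4) hold for $C_Q$.

In cases (a) and (b), $C_Q$ has no component in $\V(t'y')$, and we claim that $\iota$ drops.
If $(t,y)\cO_C$ is not principal, then $\cO_C\subsetneq\prod_Q\cO_{C_Q}\subseteq\overline{\cO}_C$, so the first entry drops.
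If $(t,y)\cO_C$ is principal, then $C_Q\cong C$ and $(t,y)\cO_C\subseteq(t',y')\cO_C$.
In case (b) this inclusion is strict, so the second entry drops.
In case (a), the product $t'y'$ is one of $t$ and $y$, so the third entry drops.
Induction now provides $x_Q\in S_Q$ and $S_Q/x_QS_Q\subseteq B_Q$ satisfying \eqref{sym: e} and (2)--(4) for $C_Q$ and the parameters $t',y',z$.

In all three cases, $D_Q=\Spec(S_Q/x_QS_Q)$ is reduced, has pure dimension $s+1$, and contains $C_Q$.
Moreover,
\begin{equation}\label{zeros: e}
\text{each of $t$, $y$, and $t'$ has zero set $\V(t',y')$ on $D_Q$.}
\end{equation}
Indeed, in case (a), $t$ and $y$ are nonconstant monomials in $t'$ and $y'$.
In cases (b) and (c), they are unit multiples of $t'$.

\smallskip
\emph{Step 3: Descent to $S$.}
By \eqref{zeros: e}, the ring $S_Q/(x_QS_Q+\n S_Q)$ has finite length over $S$.
Since $S$ is complete, $D_Q$ is finite over $S$ \cite[Theorem 8.4]{Mat86}.
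By Nakayama's lemma, $\cO_{Y,Q}$ surjects onto $S_Q/x_QS_Q$.
Hence $D_Q\to Y$ is a finite monomorphism, and so a closed immersion.
The only closed point of $D_Q$ is $Q$, so the $D_Q$ are pairwise disjoint.

Let $D$ be their union.
The closed set $\pi(D)$ has pure codimension one and contains $C$.
It therefore equals $\V(x)$ for a squarefree $x\in S$ vanishing on $C$.
By \eqref{zeros: e}, $\V(x,t)=\V(x,y)$.
This set lies in $\V(t,y)$ and has dimension at least $s$, which proves \eqref{sym: e}.

Set $B=\prod_QB_Q$.
Off $\V(t)$, the map $\pi$ is an isomorphism, and it identifies the reduced schemes $D$ and $\V(x)$.
Together with \eqref{zeros: e}, this gives (2) and (3).
As $t$ is a nonzerodivisor on $S/xS$, the finite map $S/xS\to B$ is injective.
Finally, $C$ and $C_Q$ have the same preimage in $D_Q$.
This is clear off $\V(t)$, and on $\V(t)$ both preimages consist of the closed point.
Thus (4) holds.
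\end{proof}

\subsection{Equations for a curve}
We now combine the two tools.

\begin{theorem}\label{completeCurves: T}
Let $S$ be a complete regular local ring of positive residue characteristic, with regular system of parameters $t,y,z_1,\ldots,z_s$.
Let $C$ be a curve with no component in $\V(t)$.
There exist $x\in S$ and $q_0\geq 1$ such that for every positive multiple $q$ of $q_0$, there are $h_1,\ldots,h_s\in S$ satisfying:
\begin{enumerate}
\item $C=\V(x,h_1,\ldots,h_s)$ as sets.
\item Modulo $t$, the element $x$ is a positive power of $y$, and $h_i\equiv z_i^q$.
\item For each generic point $\p$ of $C$, the ring $S_\p$ has a regular system of parameters $x,g_1,\ldots,g_s$ with $h_i\in g_i^q+xS_\p+\p^{q+1}S_\p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $x$ and $A=S/xS\subseteq B$ from Proposition \ref{pages: P}.
Since $B$ is finite over $A$ and $A_t=B_t$, we have $t^aB\subseteq tA$ for some $a$.
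Choose $c$ such that $\tau_j^c\in t^aB_j$ for all $j$.

In each $B_j$, apply Lemma \ref{freeze: L} to the equations $g_i$ of Proposition \ref{pages: P}(4), with $w_i=z_i$.
Let $q_0$ be a common multiple of the resulting integers.
For each positive multiple $q$ of $q_0$, we obtain elements $h_{ij}\in z_i^q+t^aB_j$ that define the preimage of $C$ in $\Spec(B_j)$.
The tuple $(h_{ij})_j$ lies in
\[
z_i^q+t^aB\subseteq z_i^q+tA,
\]
so it is the image of some $h_i\in z_i^q+tS$.
This gives (2).

The subsets $\V(x,h)$ and $C$ of $\Spec(A)$ have the same preimage under the surjection $\Spec(B)\to\Spec(A)$, so (1) holds.
For (3), note that $t\notin\p$.
Hence $S_\p/xS_\p$ is the localization of some $B_j$ at the prime $(g_1,\ldots,g_s)$, and it suffices to lift the $g_i$ to $S_\p$.
\end{proof}

\section{A first vanishing theorem for arithmetic rank}\label{FVT: S}

We prove Theorem \ref{A} by cutting $\V(I)$ down to a curve, spending one equation for each hypersurface section.
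The hypersurfaces must contain prescribed curves, so we cannot keep them regular.

\subsection{Passing to a hypersurface}
The following lemma is in the spirit of the induction of Eisenbud and Evans \cite{EE73}.
Its last step adapts the standard proof that an ideal needs at most one more generator than its conormal module.

\begin{lemma}\label{patch: L}
Let $I$ be an ideal of a ring $A$, and fix $x\in A$.
Suppose that
\begin{enumerate}
\item the image of $I$ in $A/xA$ has arithmetic rank at most $m$, and
\item there are $f_1,\ldots,f_m\in I$ and a closed set $Z$ with $\V(f)=\V(I)\cup Z$ and $Z\cap\V(I)\subseteq\V(x)$.
\end{enumerate}
Then $\ara(I)\leq m+1$.
\end{lemma}

\begin{proof}
Choose $w_1,\ldots,w_m$ with $\V(w,x)=\V(I+xA)$.
Replacing them by powers and subtracting multiples of $x$, we may assume that $w_i\in I$.
By (2), there exists $N$ such that $I^NA_\p\subseteq(f)A_\p$ for all primes $\p\notin Z$.
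Set
\[
h_i=xf_i+w_i^{N+1}\in I.
\]
If $\p\in\V(I)\setminus\V(x)$, then $\p\notin Z$, so $w_i^{N+1}\in\p\cdot(f)A_\p$.
By Nakayama's lemma, $(h)A_\p=(f)A_\p$, and this ideal contains $I^NA_\p$.

Let $Z'$ be the union of the components of $\V(h)$ that are not contained in $\V(I)$.
We have just shown that $Z'\cap\V(I)\subseteq\V(x)$.
Hence $x^M=g+g'$ for some $M\geq 1$, where $g\in I$ and $g'$ vanishes on $Z'$.
It follows that
\[
Z'\cap\V(g)\subseteq\V(h,x)=\V(w,x)\subseteq\V(I).
\]
Therefore $\V(h_1,\ldots,h_m,g)=\V(I)$.
\end{proof}

\subsection{Books}
The hypersurface in Proposition \ref{pages: P} consists of regular sheets bound together along $\V(t,y)$.
We give such rings a name.

\begin{definition}[Book]\label{book: D}
A \emph{book of rank $r$} is a complete local ring $(A,\m)$, together with elements $t,z_1,\ldots,z_r\in\m$ and a finite injective map $A\to B=B_1\times\cdots\times B_k$, such that:
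\begin{enumerate}
\item $A/\sqrt{tA}$ is regular, with regular system of parameters $z_1,\ldots,z_r$.
\item $A_t=B_t$.
\item Each $B_j$ is a regular local ring with a regular system of parameters $\tau_j,z_1,\ldots,z_r$, where $\tau_jB_j=\sqrt{tB_j}$.
\end{enumerate}
We call $A/\sqrt{tA}$ the \emph{spine}, and the $B_j$ the \emph{pages}.
For $1\leq d\leq r+1$, an ideal $I$ of $A$ has \emph{level $d$} if $I+(t,z_1,\ldots,z_{d-1})$ is $\m$-primary and $\dim(B_j/IB_j)\geq d$ for every $j$.
\end{definition}

A book of rank $r$ is reduced of dimension $r+1$, and its pages are complete.
The point of the definition is that books have enough hypersurface sections that are again books.

\begin{lemma}\label{cut: L}
Let $A$ be a book of rank $r\geq 1$, and let $W\subseteq\Spec(A)$ be closed of dimension at most one.
There exists $x\in\m$ vanishing on $W$ such that $A'=A/\sqrt{xA}$ is a book of rank $r-1$, and such that $IA'$ has level $d-1$ whenever $I$ has level $d\geq 2$.
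\end{lemma}

\begin{proof}
Let $C_j\subseteq\Spec(B_j)$ be the union of the curve $\V(z_1,\ldots,z_r)$ and those components of the preimage of $W$ that do not lie in $\V(\tau_j)$.
Apply Proposition \ref{pages: P} to $C_j$, with $\tau_j$ and $z_1$ in the roles of $t$ and $y$.
We obtain $x_j\in B_j$, congruent to a positive power of $z_1$ modulo $\tau_j$, and an extension $B_j/x_jB_j\subseteq\prod_lB_{jl}$.
Each $B_{jl}$ has a regular system of parameters $\tau_{jl},z_2,\ldots,z_r$.

Choose $a\geq 1$ with $t^aB\subseteq tA$, and set
\[
x=t^a\cdot(x_j)_j\in tA.
\]
If $H\subseteq\Spec(A)$ is the union of the images of the $\V(x_j)$, then $\V(x)=\V(t)\cup H$.
This set contains $W$.
Let
\[
B'=A/\sqrt{tA}\ \times\ \prod_{j,l}B_{jl},
\]
so that the old spine becomes one of the new pages.
The map $\Spec(B')\to\Spec(A')$ is finite and surjective.
Since $A'$ is reduced, $A'\to B'$ is injective.

In $B_{jl}$, the element $t$ is a unit times a positive power of $\tau_{jl}$, and $z_1\in\tau_{jl}B_{jl}$.
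For $N$ large, $t'=t+z_1^N$ is therefore a unit multiple of $t$ in every $B_{jl}$.
In $A/\sqrt{tA}$, it equals $z_1^N$.
Thus $t',z_2,\ldots,z_r$ satisfy condition (3) of Definition \ref{book: D}.
The zero set of $t'$ in $\Spec(A')$ is $\V(t,z_1)$, which gives condition (1).

Since $H\cap\V(t)\subseteq\V(t,z_1)$, the scheme $\Spec(A'_{t'})$ is the disjoint union of its closed subschemes $\V(t)\setminus\V(z_1)$ and $H\setminus\V(t)$, both taken reduced.
The first has coordinate ring $(A/\sqrt{tA})_{t'}$.
Because $A_t=B_t$, the second has coordinate ring $\prod_j(B_j/x_jB_j)_t=\prod_{j,l}(B_{jl})_{t'}$.
This gives condition (2).

Now suppose that $I$ has level $d\geq 2$.
Then $IA'+(t',z_2,\ldots,z_{d-1})$ is primary to the maximal ideal.
Also, $\dim(A/(I+tA))\geq\dim(A/I)-1\geq d-1$.
The kernel of the finite map $B_j\to B_{jl}$ is a prime of height one, so it is generated by a single element $b$.
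Hence
\[
\dim(B_{jl}/IB_{jl})=\dim\big(B_j/(IB_j+bB_j)\big)\geq d-1,
\]
and $IA'$ has level $d-1$.
\end{proof}

\begin{proposition}\label{book: P}
Let $A$ be a book of rank $r$ and positive residue characteristic.
If $I$ has level $d$ for some $d\geq 1$, then $\ara(I)\leq r$.
\end{proposition}

\begin{proof}
We induct on $d$.
Let $d=1$.
If $r=0$, the pages are discrete valuation rings, so $IB=0$ and $I=0$.
Assume that $r\geq 1$.
Each $\V(IB_j)$ is a curve with no component in $\V(\tau_j)$.
By Theorem \ref{completeCurves: T}, it is defined by elements $g_{1j},\ldots,g_{rj}$, where $g_{ij}$ is congruent to a positive power of $z_i$ modulo $\tau_j$.
After raising these elements to suitable powers, we may assume that $g_{ij}\equiv z_i^e\bmod\tau_j$, with $e$ independent of $i$ and $j$.

Choose $a$ with $t^aB\subseteq A$.
For a sufficiently divisible $q$, Lemma \ref{freeze: L} gives elements $h_{ij}\in z_i^{eq}+t^aB_j$ that again define $\V(IB_j)$.
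Then $h_i=(h_{ij})_j$ lies in $z_i^{eq}+t^aB\subseteq A$.
Since $\Spec(B)\to\Spec(A)$ is surjective, $\V(h_1,\ldots,h_r)=\V(I)$.

Now let $d\geq 2$, so that $r\geq 1$.
Apply Lemma \ref{kronecker: L} with $m=r-1$ to obtain $f_1,\ldots,f_{r-1}$ and $Z$.
Then apply Lemma \ref{cut: L} with $W=Z\cap\V(I)$ to obtain $x$ and $A'$.
By induction, $\ara(IA')\leq r-1$, and the same bound holds for the image of $I$ in $A/xA$.
Lemma \ref{patch: L} now gives $\ara(I)\leq r$.
\end{proof}

\subsection{The main theorem and its consequences}
We can now prove a slightly more general form of Theorem \ref{A}.

\begin{theorem}[cf.\ Theorem \ref{A}]\label{main: T}
Let $(S,\n)$ be an $n$-dimensional regular local ring of positive residue characteristic.
Assume that $S$ is complete or, more generally, excellent and Henselian.
For a proper ideal $I$ of $S$,
\[
\dim(S/I)\geq 1\iff H^n_I(S)=0\iff\ara(I)\leq n-1.
\]
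\end{theorem}

\begin{proof}
The third condition implies the second by the \v{C}ech complex.
The second implies the first because $H^n_\n(S)\neq 0$.

Suppose that $d=\dim(S/I)\geq 1$, and first assume that $S$ is complete.
By prime avoidance, $S$ has a regular system of parameters $t,z_1,\ldots,z_{n-1}$ whose first $d$ members are a system of parameters for $S/I$.
With these elements, $S$ is a book of rank $n-1$ with the single page $S$, and $I$ has level $d$.
Proposition \ref{book: P} gives $\ara(I)\leq n-1$.

In the excellent Henselian case, let $f_1,\ldots,f_k$ generate $I$.
By the complete case, for some $N$ the system
\[
f_j^N=\sum_{i=1}^{n-1}U_{ji}\sum_{l=1}^kV_{il}f_l\qquad(1\leq j\leq k)
\]
in the unknowns $U_{ji},V_{il}$ has a solution in $\widehat{S}$.
It has a solution in $S$ by Artin approximation \cite{Pop86}.
\end{proof}

\begin{corollary}\label{equal: C}
Let $S$ and $I$ be as in Theorem \ref{main: T}.
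Then $\ara(I)=\cd(I,S)$ if $\cd(I,S)\geq n-1$, or if $n\leq 3$.
If $\dim(S/I)\geq 1$ and the punctured spectrum of $S/I$ is disconnected, then both numbers equal $n-1$.
\end{corollary}

\begin{proof}
An $\n$-primary ideal has $\ara(I)=\cd(I,S)=n$.
Any other proper ideal has $\cd(I,S)\leq\ara(I)\leq n-1$.
This settles the case $\cd(I,S)\geq n-1$.
If $n\leq 3$ and $\cd(I,S)\leq n-2$, then every minimal prime of $I$ has height at most one.
Thus $\sqrt{I}$ is principal, and equality is clear.

For the last statement, write $\sqrt{I}=\fa\cap\fb$, where $\fa+\fb$ is $\n$-primary but neither $\fa$ nor $\fb$ is.
Since $H^n_\fa(S)=H^n_\fb(S)=0$, the Mayer--Vietoris map $H^{n-1}_I(S)\to H^n_\n(S)$ is surjective.
Hence $\cd(I,S)=n-1$.
\end{proof}

The HLVT holds over every complete local domain.
A standard example shows that Theorem \ref{main: T} does not.

\begin{example}
Let $E$ be a smooth plane cubic over a field of characteristic $p$, with a flex as origin and a rational point $P$ of infinite order.
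Let $A$ be the completed local ring at the vertex of the cone over $E$, and let $\p$ define the line over $P$.
The HLVT gives $H^2_\p(A)=0$.
If $\p=\sqrt{fA}$, then the initial form of $f$ would meet $E$ only at $P$, making $P$ a torsion point.
Hence $\ara(\p)>1$.
\end{example}

\section{Curves in excellent regular rings}\label{global: S}

Equations found in a completion need not descend to the original ring.
However, those of Theorem \ref{completeCurves: T} have the same simple shape along every branch, and this allows us to approximate them.

\subsection{Local complete intersection structures on curves}
We treat all singular points of a curve at once.
Their residue characteristics may differ.

\begin{theorem}\label{lci: T}
Let $R$ be an excellent regular ring, and let $I$ be a radical ideal of pure height $r\geq 1$ with $\dim(R/I)\leq 1$.
Suppose that the residue field at each singular point of $\Spec(R/I)$ has positive characteristic.
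Then $I$ is the radical of an ideal $J$ that is locally generated by $r$ elements.
\end{theorem}

\begin{proof}
Set $s=r-1$.
Choose $t\in R$, a nonzerodivisor on $R/I$, such that $(R/I)_t$ is regular and $(I/I^2)_t$ is free of rank $r$.
The set $\Sigma=\V(I+tR)$ consists of finitely many maximal ideals of height $r+1$.
If it is empty, take $J=I$.
Otherwise, let $\widehat{R}=\prod_{\m\in\Sigma}\widehat{R_\m}$.
The ideal $I\widehat{R}$ is radical by excellence.

For a sufficiently divisible $q$, there are $x,h_1,\ldots,h_s\in\widehat{R}$ satisfying conditions (1) and (3) of Theorem \ref{completeCurves: T} for $\V(I\widehat{R})$ in each factor.
At a singular point, this follows from that theorem, applied with suitable local parameters.
At a regular point, choose local generators $x,g_1,\ldots,g_s$ of $I$, and put $h_i=g_i^q$.

\smallskip
\emph{Step 1: Approximation.}
Set $M=s(q-1)+2$, and consider
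\[
O=(R/I^M)_t\qquad\text{and}\qquad\widehat{O}=(\widehat{R}/I^M\widehat{R})_t=\prod_\p\widehat{R}_\p/\p^M\widehat{R}_\p,
\]
where $\p$ runs over the minimal primes of $I\widehat{R}$.
Let $\Lambda$ be the image of $\widehat{R}$ in $\widehat{O}$.
The subgroups $t^k\Lambda$ define a ring topology on $\widehat{O}$.
Since $R$ surjects onto $\widehat{R}/(I^M,t^k)\widehat{R}$ for all $k$, the image of $O$ is dense in $\widehat{O}$.
Hence every ideal $\fa$ of $O$ has dense image in $\fa\widehat{O}$.

By condition (3), $I\widehat{O}$ has generators $x,g_1,\ldots,g_s$ such that
\[
h_i=g_i^q+b_ix+\varepsilon_i,\qquad\text{where } b_i\in\widehat{O}\text{ and }\varepsilon_i\in I^{q+1}\widehat{O}.
\]
The ideal $IO$ also has $r$ generators.
These two generating sets of $I\widehat{O}$ are minimal in each local factor, so they differ by an invertible matrix.
After $x$ is replaced by $\lambda x$ for a suitable unit $\lambda\in\widehat{O}$, this matrix has determinant one.
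It is then a product of elementary matrices, because $\widehat{O}$ is a finite product of local rings.

Approximate the off-diagonal entries of these elementary matrices by elements of $O$.
This produces generators $v_0,\ldots,v_s$ of $IO$ that are as close as we like to $\lambda x,g_1,\ldots,g_s$.
Choose also $\varepsilon_i'\in I^{q+1}O$ close to $\varepsilon_i$.
We take the approximations close enough that
\begin{equation}\label{close: e}
x':=\lambda^{-1}v_0\in x+t\Lambda\qquad\text{and}\qquad h_i':=v_i^q+b_ix'+\varepsilon_i'\in h_i+t\Lambda.
\end{equation}
Let $J\subseteq R$ be the preimage of the ideal
\[
\fb=(v_0,\ v_1^q+\varepsilon_1',\ \ldots,\ v_s^q+\varepsilon_s')\subseteq O.
\]
Then $I^M\subseteq J\subseteq I$.

\smallskip
\emph{Step 2: Points outside $\Sigma$.}
Let $\q\supseteq I$ be a prime not containing $t$.
Lift the $v_i$ to generators of $IR_\q$, and the $\varepsilon_i'$ to $I^{q+1}R_\q$.
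By Lemma \ref{perturb: L}, applied modulo $v_0$, the resulting lifts of the $r$ generators of $\fb$ generate an ideal containing $I^MR_\q$.
They therefore generate $JR_\q$.

\smallskip
\emph{Step 3: Points of $\Sigma$.}
By flatness, $J\widehat{R}$ is the preimage of $\fb\widehat{O}$.
Using \eqref{close: e}, lift $x'$ and the $h_i'$ to elements of $J\widehat{R}$ congruent modulo $t$ to $x$ and the $h_i$.
Let $T$ be a local factor of $\widehat{R}$, and let $J'\subseteq JT$ be the ideal generated by these $r$ lifts.

The element $t$ is a nonzerodivisor on $T/JT$ by construction, and on the one-dimensional complete intersection $T/(x,h)$.
These two rings have the same minimal primes.
By Lemma \ref{perturb: L} and the choice of $M$, both have length $q^s$ at each of them.
Formula \eqref{assoc: e} gives
\[
\ell\big(T/(JT+tT)\big)=\ell\big(T/(x,h,t)\big)=\ell\big(T/(J'+tT)\big).
\]
Thus $JT\subseteq J'+tT$.
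As $t$ is a nonzerodivisor on $T/JT$, it follows that $JT=J'+tJT$, and so $JT=J'$ by Nakayama's lemma.
By faithful flatness, $JR_\m$ is generated by $r$ elements for each $\m\in\Sigma$.
\end{proof}

\subsection{The Cowsik--Nori theorem in mixed characteristic}
Theorem \ref{B} now follows.

\begin{theorem}[cf.\ Theorem \ref{B}]\label{curves: T}
\leavevmode
\begin{enumerate}
\item Let $S$ be an $n$-dimensional excellent regular local ring of positive residue characteristic.
If $\dim(S/I)=1$, then $\ara(I)=n-1$.
\item Let $D$ be an excellent Dedekind domain whose residue fields at maximal ideals have positive characteristic, and let $m\geq 2$.
If every minimal prime of a proper ideal $I\subseteq D[X_1,\ldots,X_m]$ has height $m$, then $\ara(I)=m$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $I$ is radical.
The lower bounds follow from Krull's height theorem.
Part (1) is trivial if $n=1$, and is Theorem \ref{lci: T} for $R=S$ otherwise.

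In (2), $\V(I)$ has dimension at most one.
Its singular points are primes of height $m+1$, and such primes lie over maximal ideals of $D$.
Theorem \ref{lci: T} therefore gives a local complete intersection ideal $J$ of height $m$ with radical $I$.
Since $m>\dim(D)$, the ideal $J$ contains a polynomial monic in $X_m$ after a change of variables.
Theorem \ref{MR: T} completes the proof.
\end{proof}

\end{document}
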